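\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]

\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ty}{\mathsf{t}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Uniform Large Genus Asymptotics\\ of the $r$-Spin Intersection Numbers}
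\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine the large genus asymptotics of Witten's $r$-spin intersection numbers for every $r\geq3$, uniformly in the number of marked points and in the powers of the $\psi$-classes. We first build a formal WKB wave matrix from deformation equations written in action coordinates, so that its coefficients stay regular at double turning points. A formal Riemann--Hilbert problem with this matrix as its jump then gives an exact formula for the free energies, which we estimate coefficient by coefficient. Suitably normalised, all the numbers without primary insertions equal $\frac1\pi+O(\frac1g)$. Finally, we show that $p$ primary insertions contribute an explicit Gaussian factor in the critical range $p=O(\sqrt g)$, and we obtain an upper bound valid for all insertions.
\end{abstract}

{\small\setcounter{tocdepth}{2}\tableofcontents}

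\section{Introduction}

The $r$-spin intersection numbers
\begin{equation}\label{eq:def}
 \langle\tau_{m_1}\cdots\tau_{m_n}\rangle_g
 =\int_{\overline{\mathcal M}_{g,n}}W^r_{g,n}(a_1,\dots,a_n)\,\psi_1^{d_1}\cdots\psi_n^{d_n},
 \qquad m_i=rd_i+a_i,\quad 1\leq a_i\leq r-1,
\end{equation}
were introduced by Witten \cite{Wit}. They are governed by the $r$-KdV hierarchy \cite{FSZ}, and for $r=2$ they are the usual intersection numbers of $\psi$-classes. In that case their large genus behaviour is well understood. Delecroix, Goujard, Zograf and Zorich \cite{DGZZ} conjectured an asymptotic formula uniform in the $d_i$. Aggarwal \cite{Agg} proved it for $n=o(\sqrt g)$, and a second proof of the conjecture is given in \cite{GY}. Building on \cite{GNYZ}, Guo, Yang and Zagier \cite{GYZ} removed the restriction on $n$ and described the effect of the insertions with $d_i=0$. See also \cite{LX,WLQ} for recent uniform results on Weil--Petersson volumes.

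\medskip

Much less is known for $r\geq3$. One-point numbers were studied in \cite{BrH,DYZ}. The closest earlier work is that of Eynard, Garcia-Failde, Giacchetto, Gregori and Lewa\'nski \cite{EGGGL}, who obtained the large genus expansion for \emph{fixed} $n$. This does not reach the genus $g$ free energy of a deformed model, which involves numbers with $n$ of order $g$. The arguments of \cite{Agg,GYZ} rely on the positivity of the Virasoro recursion, and the $W$-constraints for $r\geq3$ have no such positivity. Borot, Eynard and Giacchetto \cite[Section~1.4]{BEG} point out that even uniform upper bounds are missing and call for new techniques. Our purpose is to solve the uniform problem. With
\[
 \chi=2g-2+n,\qquad A=\frac{2r}{r+1}\sin\frac\pi r,\qquad m!_{(r)}=a(a+r)\cdots(a+rd),
\]
we prove that, whenever the degrees match and all $d_i\geq1$,
\begin{equation}\label{eq:intro}
 \langle\tau_{m_1}\cdots\tau_{m_n}\rangle_g
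 =\frac{r^{\,d_1+\dots+d_n+1-g}\,\Gamma(\chi)}{2\pi\sin\frac\pi r\;A^{\chi}}
  \prod_{i=1}^n\frac{2\sin\frac{\pi a_i}r}{m_i!_{(r)}}\;\Bigl(1+O\bigl(g^{-1}\bigr)\Bigr),
\end{equation}
with an implied constant depending only on $r$. For fixed $n$ this is the leading term found in \cite{EGGGL}. Theorem~\ref{thm:main} also allows $p$ indices with $d_i=0$. It gives the asymptotics for $p=O(\sqrt g)$, where an explicit Gaussian factor appears. For unrestricted $p$ it gives an upper bound only.

\medskip

The obstacle can be read off from the spectral curve. Insertions deform the curve. For the deformation that dominates \eqref{eq:def}, the difference between the actions on two neighbouring sheets is proportional to
\[
 \zeta^{r+1}-\frac1\chi\sum_{i=1}^n\zeta^{m_i}.
\]
The degree constraint says exactly that the derivative of this function vanishes at $\zeta=1$. A double turning point therefore lies where the estimates are needed, and any recursion that divides by differences of spatial eigenvalues degenerates there. Alameddine, Marchal, Nikolaev and Orantin \cite{AMNO} met this degeneracy for the Painlev\'e~I system. They removed it by constructing the wave matrix from the deformation equation, and by moving the spatial variable and the time together so that the action becomes the independent variable. They then identified the result through a Riemann--Hilbert problem to which the double turning point contributes no jump. We follow them in using a problem of this kind, and our use of action coordinates resembles theirs. For $r\geq3$ there are $r-1$ independent action differences, so a single time is not enough. We use instead all deformations of a polynomial of degree $r+1$, with its critical values as coordinates. The resulting wave matrix is regular as long as the \emph{actions} are distinct.

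\medskip

Several other ingredients are classical. Matching critical values with those of a polynomial phase goes back to \cite{CFU,Urs}. Our matrix $R$ is, up to normalisation, the formal solution attached to the Frobenius manifold $A_r$ \cite{Dub}, and its late terms are found as in \cite{BH}. The variational formula for the tau function is of the type studied in \cite{JMU,Wid,Caf}, and the convolution estimates follow Bender \cite{Ben}. That the large genus behaviour is governed by the late terms of higher Airy functions is the insight of \cite{EGGGL}.

\medskip

Section~\ref{sec:setup} fixes the notation and states the main theorem. Section~\ref{sec:WKB} constructs the formal wave matrix, and Section~\ref{sec:RH} derives the formula for the free energies. Section~\ref{sec:estimates} proves the main theorem. The late terms are computed in Appendix~\ref{app:late}, the norm estimates are proved in Appendix~\ref{app:norms}, and the principal coefficient is evaluated in Appendix~\ref{app:principal}.

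\section{The $r$-Spin Intersection Numbers}\label{sec:setup}

\subsection{Notation and asymptotic conventions}

Fix $r\geq3$ and put
\[
 \omega=e^{2\pi\ii/r},\qquad c=\frac r{r+1},\qquad \alpha_a=2\sin\frac{\pi a}r\quad(1\leq a\leq r-1),\qquad A=c\,\alpha_1 .
\]
An index $m$ is a positive integer not divisible by $r$, written $m=rd+a$. It is \emph{primary} if $d=0$ and a \emph{descendant} otherwise. The letter $K$ denotes a positive constant depending only on $r$, which may change from line to line. The same applies to implied constants.

We set $\lambda=z^r$ and $z_l=\omega^lz$ for $l\in\mathbb Z/r\mathbb Z$. A prime on a function denotes $\partial_\lambda$, and $\Res$ is the coefficient of $\lambda^{-1}$. The symbols $[\,\cdot\,]_+$ and $[\,\cdot\,]_-$ extract the nonnegative and the negative powers of $z$. We write $\cE=\hbar\partial_\hbar$. For a Laurent series in $z$, or a matrix of such series, $|f|$ is the sum of the absolute values of all its coefficients. This norm is submultiplicative.

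\subsection{The main theorem}

In \eqref{eq:def}, Witten's class is normalised as a cohomological field theory \cite{Wit,PV}, with labels shifted by one. Thus $\langle\tau_1\tau_a\tau_{r-a}\rangle_0=1$ and $\langle\tau_{r+1}\rangle_1=\frac{r-1}{24}$. The number \eqref{eq:def} vanishes unless
\begin{equation}\label{eq:selection}
 m_1+\dots+m_n=(r+1)\chi,\qquad \chi=2g-2+n .
\end{equation}
For $\mm=(m_1,\dots,m_n)$ satisfying \eqref{eq:selection}, let $|d|=\sum d_i$ and
\begin{equation}\label{eq:C}
 C(\mm)=\frac{r^{\,g-1-|d|}\,\alpha_1A^\chi}{\Gamma(\chi)}
 \prod_{i=1}^n\frac{m_i!_{(r)}}{\alpha_{a_i}}\;\langle\tau_{m_1}\cdots\tau_{m_n}\rangle_g .
\end{equation}
By the dilaton equation, $C(\mm)$ does not change when an entry $r+1$ is appended. We call $\mm$ \emph{reduced} if it has no such entry. Let $p$ be the number of its primary entries, and define
\begin{equation}\label{eq:Q}
 Q(\mm)=\frac A{r\chi}\sum_{\{i_1,i_2\}}\frac{a_{i_1}a_{i_2}}{\alpha_{a_{i_1}}\alpha_{a_{i_2}}}
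 \sum_{L}|L|!\;\alpha_\mu\prod_{j\in L}\frac{A\,a_j(r+a_j)}{r\chi\,\alpha_{a_j}},
 \qquad \mu=r+1-a_{i_1}-a_{i_2}-\sum_{j\in L}(a_j-1).
\end{equation}
The first sum runs over the pairs of positions carrying primary entries. The second runs over the sets $L\subset\{j:d_j=1\}$, possibly empty, for which $\mu\geq1$. For reduced $\mm$ we have $|L|\leq r-2$, and hence $0\leq Q(\mm)\leq Kp^2/g$.

\begin{theorem}[Uniform large genus asymptotics]\label{thm:main}
There is a constant $K$, depending only on $r$, such that for every $g\geq2$ and every reduced $\mm$ satisfying \eqref{eq:selection},
\begin{equation}\label{eq:main}
 \Bigl|\pi\,C(\mm)-e^{-Q(\mm)}\Bigr|\leq K\,\frac{1+p}g\,e^{Kp^2/g}.
\end{equation}
\end{theorem}

The proof is completed in Section~\ref{sec:proof}. The following consequences are immediate, and the first one contains \eqref{eq:intro}.

\begin{corollary}[Universal constant, positivity and upper bound]\label{cor:main}
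Let $g\geq2$ and let $\mm$ satisfy \eqref{eq:selection}, with $n$ arbitrary.
\begin{enumerate}
\item If $p\leq\sqrt g$, then $C(\mm)=\frac1\pi+O\bigl(\frac{1+p^2}g\bigr)$.
\item For each $P_0>0$, all the numbers \eqref{eq:def} with $p\leq P_0\sqrt g$ are positive once $g$ is large enough.
\item For every $p$, we have $|C(\mm)|\leq Ke^{Kp^2/g}$.
\end{enumerate}
\end{corollary}

Let $F_g(t)=\sum_n\frac1{n!}\sum_{\mm}\langle\tau_{m_1}\cdots\tau_{m_n}\rangle_g\,t_{m_1}\cdots t_{m_n}$. Uniformity in $n$ allows us to sum over the insertions.

\begin{corollary}[Free energies in a descendant background]
Suppose that $t_m=0$ for $m\leq r+1$ and $t_m\geq0$ otherwise. Then, uniformly in $t$,
\[
 F_g(t)=\bigl(1+O(g^{-1})\bigr)\frac{r^{1-g}\,\Gamma(2g-2)}{\pi\alpha_1}\,
 [\zeta^0]\Bigl(A\zeta^{r+1}-\sum_m\frac{r^d\alpha_a}{m!_{(r)}}\,t_m\zeta^m\Bigr)^{2-2g}.
\]
\end{corollary}

\begin{proof}
Expand the power by the binomial series and compare with \eqref{eq:intro}. There are finitely many terms, all of them nonnegative.
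\end{proof}

\begin{remark}
The range $p=o(\sqrt g)$ for the limit $\frac1\pi$ is optimal. Indeed, if all the primary entries equal $1$, then $Q\geq\frac{p(p-1)}{2(r+1)\chi}$, while $\chi=O(g)$ for $p=O(\sqrt g)$. Formula \eqref{eq:Q} at $r=2$ reads $Q=\frac{p(p-1)}{6\chi}$, in agreement with \cite[Corollary~1]{GYZ}. In that case the two neighbours of a sheet coincide, and the limit of \eqref{eq:C} is $\frac1{2\pi}$.
\end{remark}

\subsection{The tau function}

We pass to the KP normalisation
\[
 T_m=\frac{(-r)^d}{m!_{(r)}}\,t_m,\qquad \xi=\sum_mT_mz^m,\qquad
 \cF=\sum_{g\geq0}(-r)^{g-1}\hbar^{2g-2}F_g=\sum_k\hbar^k\cF_k .
\]
With $\partial_m=\partial/\partial T_m$, we then have
\begin{equation}\label{eq:Taylor}
 \partial_{m_1}\cdots\partial_{m_n}\cF_{2g-2}\big|_{T=0}
 =(-r)^{g-1-|d|}\prod_im_i!_{(r)}\;\langle\tau_{m_1}\cdots\tau_{m_n}\rangle_g .
\end{equation}
The dilaton equation becomes
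\begin{equation}\label{eq:dilaton}
 k\,\cF_k=-\sum_m\bigl(T_m+c\,\delta_{m,r+1}\bigr)\partial_m\cF_k,\qquad k\geq2 .
\end{equation}
For $0\leq e\leq r-1$, consider the formal Laplace expansion at the critical point $y=z$,
\[
 \varphi_e(z)=\Bigl(\frac{rz^{r-1}}{2\pi\hbar}\Bigr)^{\frac12}\exp\Bigl(-\frac{cz^{r+1}}\hbar\Bigr)
 \int y^e\exp\Bigl(\frac1\hbar\Bigl(\lambda y-\frac{y^{r+1}}{r+1}\Bigr)\Bigr)\dd y
 =z^e\bigl(1+O(\hbar z^{-r-1})\bigr).
\]
Let $\mathsf W$ be the span of $\varphi_0,\dots,\varphi_{r-1}$ over the polynomials in $\lambda$. Scalars are Laurent polynomials in $\hbar$, and we complete with respect to $T$. The main external input is the following form of Witten's conjecture. It combines \cite{FSZ} with the description in \cite{KS,AvM} of the $r$-KdV tau function satisfying the string equation.

\begin{theorem}[\cite{FSZ,KS,AvM}]\label{thm:FSZ}
The series $e^{\cF}$ is the tau function of $\mathsf W$ in the times $T_m/\hbar$. In other words (see \cite[Section~3]{SW}), $e^{-\xi/\hbar}\mathsf W$ is the graph of a map $\mathcal A_T$ from polynomials in $z$ to series in negative powers of $z$, and
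\begin{equation}\label{eq:SW}
 \hbar\,\partial_m\cF=-\tr\bigl(v\mapsto[z^m\mathcal A_Tv]_+\bigr).
\end{equation}
\end{theorem}

As a check on the conventions, Laplace's method gives $\frac{(r-1)(2r+1)}{24r}$ for the coefficient of $\hbar z^{-r-1}$ in $\varphi_0$. Sato's formula gives $\frac{r-1}{24r}+\frac1{6r}\binom r2$, which is the same number.

\section{The Formal WKB Wave Matrix}\label{sec:WKB}

\subsection{The deformation equations}

For $b\in\mathbb C^r$, put $\Phi_b(y)=-\frac{y^{r+1}}{r+1}+\sum_{e=0}^{r-1}b_ey^e$. Suppose that its critical points $y_l$ are distinct, and set $u_l=\Phi_b(y_l)$ and $f_l=-\partial_y^2\Phi_b(y_l)$. Laplace's method at $y_l$ defines power series in $\hbar$,
\[
 I_{e,l}=\Bigl(\frac{f_l}{2\pi\hbar}\Bigr)^{\frac12}\exp\Bigl(-\frac{u_l}\hbar\Bigr)\int y^e\exp\Bigl(\frac{\Phi_b(y)}\hbar\Bigr)\dd y=y_l^e+O(\hbar),
\]
whose coefficients are polynomials in $b$, $y_l$ and $1/f_l$. Choose square roots $\varrho_l=(rz_l^{r-1}/f_l)^{1/2}$ and define
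\begin{equation}\label{eq:Psi0}
 \Psi_0=\bigl(\varrho_lI_{e,l}\exp(u_l/\hbar)\bigr)_{e,l}=DR\,e^{U/\hbar},\qquad
 D=(\varrho_ly_l^e)_{e,l},\quad U=\diag(u_l),\quad R=I+\sum_{j\geq1}R_j\hbar^j .
\end{equation}
We also write $\Theta=R^{-1}\cE R=\sum_{j\geq1}\Theta_j\hbar^j$ and $V=[U,R_1]$.

\begin{lemma}[Deformation equations]\label{lem:deformation}
At fixed $z$, the matrices $\hbar(\partial_{b_e}\Psi_0)\Psi_0^{-1}$ and $\hbar(\cE\Psi_0)\Psi_0^{-1}$ are polynomial in $b$ and affine in $\hbar$. Moreover,
\begin{equation}\label{eq:diag}
 (\cE+1)\diag\Theta=\diag(R^{-1}VR).
\end{equation}
\end{lemma}

\begin{proof}
Both derivatives produce integrals of polynomials in $y$ of degree at most $2r$. Divide such a polynomial by $\partial_y\Phi_b$ and use $\int(q\,\partial_y\Phi_b+\hbar\,\partial_yq)e^{\Phi_b/\hbar}\dd y=0$. The quotient $q$ has degree at most $r$, so one division suffices. This proves the first assertion.

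It follows that $(\cE R)R^{-1}-RUR^{-1}/\hbar$ contains only the powers $\hbar^{-1}$ and $\hbar^0$, so it equals $V-U/\hbar$. Hence $\Theta-U/\hbar=R^{-1}(V-U/\hbar)R$. Applying $\cE$ to this identity and adding it to the result gives $(\cE+1)\Theta=R^{-1}VR+[\Theta,U]/\hbar$. The commutator has zero diagonal.
\end{proof}

\subsection{Action coordinates}

We now take $z=1$ and use the critical values as coordinates. For $\delta=(\delta_1,\dots,\delta_{r-1})$, set
\[
 u_l(\delta)=c\,\omega^l+\sum_{a=1}^{r-1}\delta_a\omega^{al},\qquad
 \mathsf d(\delta)=A-\sum_{a=1}^{r-1}\alpha_a|\delta_a| .
\]

\begin{lemma}[Separation of the actions]\label{lem:separation}
For $1\leq\ell\leq r-1$, we have $|u_l(\delta)-u_{l+\ell}(\delta)|\geq\frac{\alpha_\ell}{\alpha_1}\mathsf d(\delta)$.
\end{lemma}

\begin{proof}
By the triangle inequality, it suffices to show that $|1-\omega^{a\ell}|/\alpha_\ell\leq\alpha_a/\alpha_1$. This reads $|h(\phi)|\leq h(\frac\pi r)$, where $h(\phi)=\frac{\sin a\phi}{\sin\phi}$ and $\phi=\frac{\pi\ell}r$. By symmetry we may assume $2\leq a\leq\frac r2$ and $\ell\leq\frac r2$. The function $h$ is a polynomial in $\cos\phi$ with real zeros, the largest being $\cos\frac\pi a$. It is therefore nonnegative and decreasing on $(0,\frac\pi a]$, which settles the case $\phi\leq\frac\pi a$. Otherwise $|h(\phi)|\leq1/\sin\frac\pi a\leq h(\frac\pi{2a})\leq h(\frac\pi r)$.
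\end{proof}

The map sending $b$ to its set of critical values is a finite covering over the sets of $r$ distinct numbers \cite{Loo}. The domain $\{\mathsf d>0\}$ is convex. It therefore carries a unique holomorphic family $b(\delta)$ with critical values $u_l(\delta)$ and $\Phi_{b(0)}=y-\frac{y^{r+1}}{r+1}$. We choose $\varrho_l=1$ at $\delta=0$ and denote the resulting holomorphic matrices $R_j$ by $\hat R_j(\delta)$. Their late terms are compared with
\[
 \hat S_j(\delta)=\Gamma(j)\sum_{l}\sum_\pm\frac{\kappa_\pm}{(u_l-u_{l\pm1})^j}\,E_{l\pm1,l},
 \qquad \kappa_\pm=\pm\frac{e^{\pm\pi\ii/r}}{2\pi\ii},
\]
where $E_{l',l}$ are the elementary matrices.

\begin{proposition}[Late terms in action coordinates]\label{prop:late}
Let $\mathsf d_0=\frac A{4r+6}$. There are constants $K$ and $\mathsf L>1$ such that, for all $j\geq1$ and all $\delta$ with $\mathsf d(\delta)\geq\mathsf d_0$,
\begin{equation}\label{eq:late}
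 |\hat R_j(\delta)-\hat S_j(\delta)|\leq K\,\Gamma(j)\Bigl(\frac1j\sum_l|u_l-u_{l+1}|^{-j}+\bigl(\mathsf L\,\mathsf d(\delta)\bigr)^{-j}\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
See Appendix~\ref{app:late}.
\end{proof}

\subsection{The moving family}

We next let $b$ depend on the spatial variable and on the times simultaneously. Put
\[
 \mathbf n(z)=(1,z,\dots,z^{r-1})^{\mathsf T},\qquad N=\bigl(\mathbf n(z_0),\dots,\mathbf n(z_{r-1})\bigr),\qquad Z=\diag(z_l).
\]
Then $\Lambda=NZN^{-1}$ is polynomial in $\lambda$, and $\Lambda^{-1}$ is polynomial in $\lambda^{-1}$. We use the grading
\begin{equation}\label{eq:grading}
 \deg z=1,\qquad\deg\hbar=r+1,\qquad\deg T_m=r+1-m .
\end{equation}

\begin{lemma}[The moving family]\label{lem:family}
There is a unique $b(\lambda,T)\in\mathbb C[\lambda][[T]]^r$, with $b(\lambda,0)=(0,\lambda,0,\dots,0)$, whose critical value at the critical point $y(z)=z+O(T)$ has the form
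\[
 u(z)=cz^{r+1}+\xi+u_-,\qquad u_-=[u]_- .
\]
Take $y_l=y(z_l)$ and $\varrho_l=1+O(T)$. There is a unique factorisation
\[
 D=PN_T,\qquad N_T=Y_0N,
\]
in which $P=I+O(T)$ has entries in $\mathbb C[\lambda][[T]]$ and $Y_0-I$ has entries in $\lambda^{-1}\mathbb C[\lambda^{-1}][[T]]$.

Let $f$ be either $u_-$ or $Y_0-I$, and let $m_1,\dots,m_s\neq r+1$ include exactly $q$ primary indices. Then $\partial_{m_1}\cdots\partial_{m_s}f|_{T=0}$ has norm at most $K^ss!$ and involves only powers $z^{-\mu}$ with $\mu\leq r(q+1)$. It vanishes unless $s\leq(r+1)q$. For $f=u_-$, it also vanishes unless $q\geq2$.
\end{lemma}

\begin{proof}
Work in the Banach algebra of Laurent series with $|f|<\infty$. Identify $b-b(\lambda,0)$ with the power series $\beta=\sum_eb_e(z^r)z^e-z^{r+1}$. Since $rz^{r-1}$ is invertible, the implicit function theorem gives $y$ and $u$ as analytic functions of small $\beta$, and $u=cz^{r+1}+\beta+O(|\beta|^2)$. The inverse function theorem now solves $[u]_+=cz^{r+1}+\xi$ for $\sum|T_m|$ small. The substitution $z\mapsto\omega z$ permutes the columns of $D$ and $N$ in the same way, so $DN^{-1}$ is a series in $\lambda$ close to $I$. The inverse function theorem applied to $(P,Y_0)\mapsto PY_0$ gives the factorisation. The same linearisations give formal uniqueness, and Cauchy's estimates give the bound $K^ss!$.

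By uniqueness, $u$ is homogeneous of degree $r+1$ for \eqref{eq:grading}, and the $(e,e')$ entries of $P$ and $Y_0$ have degree $e-e'$. The same argument applies to $b_e$, which has degree $r+1-e$. In particular each Taylor coefficient is a monomial in $z$. Put $w=\sum_i(r+1-m_i)$, so that $w\leq rq-(s-q)$. A power $z^{-\mu}$ in $u_-$ requires $w=r+1+\mu\geq r+2$. A power $z^{-\mu}$ in $Y_0-I$ has $\mu\geq r$ and requires $w=\mu+e-e'\geq1$. The remaining assertions follow.
\end{proof}

From now on, $\Psi_0$, $U$, $R$, $\Theta$ and $V$ refer to this family. Adding a constant to $\Phi_b$ does not change $R$. The rescaling $y\mapsto zy$ therefore gives
\begin{equation}\label{eq:pullback}
 R_j=z^{-(r+1)j}\hat R_j(\delta),\qquad
 \delta_a=z^{-r-1}\times\bigl(\text{the terms of $\xi+u_-$ with exponent}\equiv a\bmod r\bigr).
\end{equation}
We define $S_j=z^{-(r+1)j}\hat S_j(\delta)$ in the same way.

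\begin{remark}[Regularity at double turning points]
The spatial equation satisfied by $\Psi_0$ has leading eigenvalues $u_l'$. They do not appear in \eqref{eq:late} or \eqref{eq:pullback}, which involve only the actions $u_l$. At the double turning point described in the introduction, the action difference has modulus $A(2g-2)/\chi$, which is nonzero.
\end{remark}

\section{The WKB Riemann--Hilbert Problem}\label{sec:RH}

Define $J=N_TRN_T^{-1}=I+O(\hbar)$. Its coefficients are invariant under $z\mapsto\omega z$, so their entries belong to $\mathbb C[\lambda^{\pm1}][[T]]$.

\begin{problem}[The formal WKB Riemann--Hilbert problem]\label{prob:RH}
Find $Y=I+\sum_{j\geq1}Y_j\hbar^j$ such that
\begin{enumerate}
\item each $Y_j$ contains only negative powers of $\lambda$;
\item $H=YJ^{-1}$ contains only nonnegative powers of $\lambda$.
\end{enumerate}
\end{problem}

The problem has a unique solution, given by
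\begin{equation}\label{eq:recursion}
 Y_j=-\Bigl[\sum_{i=0}^{j-1}Y_i\,(J^{-1})_{j-i}\Bigr]_-,
\end{equation}
where the term $i=0$ means $(J^{-1})_j$. The $(e,e')$ entries of $J$, $Y$ and $H$ are homogeneous of degree $e-e'$. Consequently, each Taylor coefficient in $T$ of $H^{\pm1}$ is a polynomial in $(\lambda,\hbar)$. Each Taylor coefficient of $Y^{\pm1}$ is a series in $\lambda^{-1}$ with coefficients polynomial in $\hbar$.

\begin{theorem}[Identification of the free energies]\label{thm:identity}
For every $k\geq2$,
\begin{equation}\label{eq:identity}
 k\,\cF_k=-\Res\tr\bigl(N_T^{-1}N_T'\,\Theta_k\bigr)-\Res\tr\bigl(U'\,\Theta_{k+1}\bigr)
 -[\hbar^k]\Res\tr\bigl(Y^{-1}Y'\,J^{-1}\cE J\bigr).
\end{equation}
In genus zero,
\begin{equation}\label{eq:genus0}
 \partial_m\cF_{-2}=-m\,[z^{-m}]u_- .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1. The point of the Grassmannian.}
By Lemma~\ref{lem:deformation} and Taylor's formula in $b$, the matrix $\Psi_0$ is obtained from its value at $T=0$ by left multiplication by a matrix $I+O(T)$ over $\mathbb C[\lambda,\hbar^{\pm1}][[T]]$. Put $U_-=\diag(u_-(z_l))$. The entries of the first column of $DRe^{U_-/\hbar}$ therefore form a basis of $e^{-\xi/\hbar}\mathsf W$ over the polynomials in $\lambda$. Since $DR=PJN_T=PH^{-1}YN_T$, this column equals $PH^{-1}X\mathbf n(z)$, where
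\[
 X=YN_T\,e^{U_-/\hbar}N^{-1}=YY_0\exp\bigl(u_-(\Lambda)/\hbar\bigr).
\]
The matrices $(PH^{-1})^{\pm1}$ contain only nonnegative powers of $\lambda$, and $X^{\pm1}$ contain only nonpositive ones.

Identify a row vector $v(\lambda)$ with the series $v\,\mathbf n(z)$. Then $e^{-\xi/\hbar}\mathsf W$ is the set of polynomial row vectors multiplied on the right by $X$. Multiplication by $z$ becomes right multiplication by $\Lambda$. Hence
\[
 \mathcal A_Tv=[vX^{-1}]_+X-v=-[vX^{-1}]_-X .
\]

\smallskip
\noindent\emph{Step 2. First derivatives.}
Let $M=\sum_{s\geq0}M_{-s}\lambda^{-s}$ and $\tilde M=\sum_s\tilde M_s\lambda^s$, the latter having finitely many positive powers. In the monomial basis, the map $v\mapsto[[vM]_-\tilde M]_+$ has trace $\sum_{s\geq1}s\tr(M_{-s}\tilde M_s)=\Res\tr(M\tilde M')$. Take $M=X^{-1}$ and $\tilde M=X\Lambda^m$. Then \eqref{eq:SW} gives $\hbar\partial_m\cF=\Res\tr(X^{-1}X'\Lambda^m)$, that is,
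\[
 \hbar\,\partial_m\cF=\Res\tr\bigl(Y^{-1}Y'N_TZ^mN_T^{-1}\bigr)
 +\Res\tr\Bigl(\bigl(N_T^{-1}N_T'-N^{-1}N'+\hbar^{-1}U_-'\bigr)Z^m\Bigr).
\]
The coefficient of $\hbar^{-1}$ is \eqref{eq:genus0}. Only the first term contributes to positive powers of $\hbar$. Put $\Pi=N_TUN_T^{-1}$. We have $Y^{-1}Y'=O(\lambda^{-2})$ and $N_TU_-N_T^{-1}=Y_0u_-(\Lambda)Y_0^{-1}=O(1)$ at infinity, so their product has no residue. The dilaton equation \eqref{eq:dilaton} thus becomes
\begin{equation}\label{eq:step2}
 k\,\cF_k=-[\hbar^k]\Res\tr\bigl(Y^{-1}Y'\,\Pi/\hbar\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 3. Use of the deformation equation in $\hbar$.}
Set $\Psi=P^{-1}\Psi_0=JN_Te^{U/\hbar}$ and
\[
 \mathcal M_\hbar=(\cE\Psi)\Psi^{-1},\qquad\mathcal M_\lambda=\Psi'\Psi^{-1}.
\]
By Lemma~\ref{lem:deformation}, both matrices contain only the powers $\hbar^{-1}$ and $\hbar^0$, and $\mathcal M_\hbar$ has no negative power of $\lambda$. By definition, $\Pi/\hbar=J^{-1}\cE J-J^{-1}\mathcal M_\hbar J$. Inserted in \eqref{eq:step2}, the first summand gives the last term of \eqref{eq:identity}. For the second, $Y=HJ$ implies $JY^{-1}Y'J^{-1}=H^{-1}H'+J'J^{-1}$, and $H^{-1}H'\mathcal M_\hbar$ has no residue. Its contribution is therefore $[\hbar^k]\Res\tr(J'J^{-1}\mathcal M_\hbar)$. Finally,
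\[
 J'J^{-1}=\mathcal M_\lambda-JN_T\bigl(N_T^{-1}N_T'+U'/\hbar\bigr)(JN_T)^{-1},
 \qquad
 (JN_T)^{-1}\mathcal M_\hbar\,JN_T=\Theta-U/\hbar .
\]
The product $\mathcal M_\lambda\mathcal M_\hbar$ has no positive power of $\hbar$. What remains is the sum of the first two terms of \eqref{eq:identity}.
\end{proof}

\begin{remark}
This proof is also valid for $r=2$. For $k=2$, the coefficients of $T_9$ in the three terms of \eqref{eq:identity} are then $-\frac{35}{128}$, $0$ and $\frac{35}{512}$. By \eqref{eq:Taylor}, they give the known value $\int_{\overline{\mathcal M}_{2,1}}\psi_1^4=\frac1{1152}$.
\end{remark}

\section{Uniform Estimates}\label{sec:estimates}

Fix $g\geq2$ and a reduced $\mm$ satisfying \eqref{eq:selection}, and put $k=2g-2$. Since $\sum(m_i-r-1)=(r+1)k$, we have
\begin{equation}\label{eq:nbound}
 1\leq n\leq(r+1)(k+p).
\end{equation}
Introduce commuting variables $x_1,\dots,x_n$ with $x_i^2=0$, and substitute $T_m=\sum_{i:\,m_i=m}x_i$. For $I\subset[n]=\{1,\dots,n\}$, write $x_I=\prod_{i\in I}x_i$. The number \eqref{eq:Taylor} is then $[x_{[n]}]\cF_k$.

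\subsection{Two norms}

The \emph{type} $\ty$ of a position $i$ consists of $a_i$ and of whether $m_i$ is primary. There are $2r-2$ types. Let $n_\ty$ be the number of positions of type $\ty$, and let $\alpha_\ty$ be their common value of $\alpha_{a_i}$. For $I\subset[n]$, the multi-index $\nu(I)$ counts the positions of each type in $I$. Choose radii $\rho_\ty\leq n_\ty/\chi$, positive whenever $n_\ty>0$, and define
\[
 f_\nu=\frac1{\nu!}\max_{\nu(I)=\nu}\bigl|[x_I]f\bigr|,\qquad
 \|f\|_1=\sum_\nu f_\nu\rho^\nu,\qquad \|f\|_\infty=\max_\nu f_\nu\rho^\nu .
\]
Counting subsets gives $(f\tilde f)_\nu\leq\sum_{\nu'}f_{\nu'}\tilde f_{\nu-\nu'}$. Hence $\|\cdot\|_1$ is submultiplicative, and the $\infty$-norm of a product is at most the $\infty$-norm of either factor times the $1$-norm of the other. The projections $[\,\cdot\,]_\pm$ are contractions for both norms. With $\Omega=\prod_\ty n_\ty!\,\rho_\ty^{-n_\ty}$, we have
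\begin{equation}\label{eq:extraction}
 \bigl|[x_{[n]}]f\bigr|\leq\Omega\|f\|_\infty,\qquad
 \bigl|[x_{[n]}](x_if)\bigr|\leq\frac\Omega\chi\|f\|_\infty .
\end{equation}

\begin{definition}[Tame series]
Let $\gamma_j=\Gamma(j)G^j$ with $0<G\leq K$. Let $0<w_j\leq1$ satisfy $w_i\leq Kw_j$ whenever $i\geq j/2$. A series $\phi=\sum\phi_j\hbar^j$ is \emph{tame} for $(\gamma,w)$ if $\|\phi_0\|_1\leq K$ and
\[
 \|\phi_j\|_1\leq Kj^{2r}\gamma_j,\qquad\|\phi_j\|_\infty\leq K\gamma_jw_j,\qquad j\geq1 .
\]
\end{definition}

The first bound allows a polynomial loss. This is harmless, because we only apply it to the factor of lower order in a product.

\begin{lemma}[Convolution estimates]\label{lem:convolution}
If $\phi$ and $\psi$ are tame, then so is $\phi\psi$, and
\begin{equation}\label{eq:convolution}
 \sum_{0<i<j}\min(i,j-i)\,\|\phi_i\psi_{j-i}\|_\infty\leq\frac Kj\,\gamma_jw_j .
\end{equation}
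If $\psi=I+O(\hbar)$ is tame, then so are $\psi^{-1}$ and the series $\phi=I+O(\hbar)$ defined by $\phi_j=-[\sum_{i<j}\phi_i\psi_{j-i}]_-$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:convolution}.
\end{proof}

\begin{proposition}[Reduction to one term]\label{prop:reduction}
Suppose that $R$ is tame, and that $N_T^{\pm1}$, $\lambda N_T'$, $u_-$ and $\lambda u_-'$ have $1$-norm at most $K$. Then
\[
 \Bigl|[x_{[n]}]\Bigl(\cF_k+\Res\tr\bigl(N_T^{-1}N_T'R_k\bigr)\Bigr)\Bigr|\leq K\,\frac{1+p}k\,\Omega\gamma_kw_k .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:convolution} and \eqref{eq:recursion}, the series $R^{-1}$, $J^{\pm1}$ and $Y^{\pm1}$ are tame. We estimate the three terms of \eqref{eq:identity}.

First, $\Theta_k-kR_k=\sum_{0<i<k}(k-i)(R^{-1})_iR_{k-i}$ has $\infty$-norm at most $K\gamma_kw_k$, by \eqref{eq:convolution}.

Second, $\|V\|_1\leq K$, so $R^{-1}VR$ is tame. Identity \eqref{eq:diag} gives
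\[
 \|\diag\Theta_{k+1}\|_\infty\leq\frac K{k+2}\gamma_{k+1}w_{k+1}\leq K\gamma_kw_k .
\]
The entries of $\lambda U'$ are $\sum_i\frac{m_i}rx_iz_l^{m_i}$ plus terms of bounded $1$-norm. By \eqref{eq:extraction} and \eqref{eq:selection}, the coefficient of $x_{[n]}$ in the second term is $O(\Omega\gamma_kw_k)$.

Third, homogeneity shows that $Y_j$ involves only powers $z^{-\mu}$ with $\mu\leq(r+1)j+rp+r$. Applying $\lambda\partial_\lambda$ to $Y_j$ thus costs a factor $K(j+p)$ in either norm. We may therefore write
\[
 \lambda Y^{-1}Y'=\sum_{i\geq1}(i+p)\,\phi_i\hbar^i,\qquad J^{-1}\cE J=\sum_{i\geq1}i\,\psi_i\hbar^i,
\]
with $\phi$ and $\psi$ tame. Since $(i+p)(k-i)\leq(1+p)k\min(i,k-i)$, estimate \eqref{eq:convolution} bounds the third term by $K(1+p)\gamma_kw_k$ in $\infty$-norm. Division by $k$ ends the proof.
\end{proof}

\subsection{Choice of the radii}

Let $\varepsilon_0\in(0,1]$ be sufficiently small and $k_0$ sufficiently large, both depending only on $r$. The \emph{main range} consists of the data with $p\leq\varepsilon_0k$ and $k\geq k_0$. In this range $\chi\leq(2r+3)k$, by \eqref{eq:nbound}. We put
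\[
 \mathfrak m=\Gamma(\chi)A^{-\chi}\prod_{i=1}^n\alpha_{a_i}.
\]

\begin{lemma}[Estimates in the main range]\label{lem:sharp}
In the main range, take $\rho_\ty=\frac{An_\ty}{\chi\alpha_\ty}$. The hypotheses of Proposition~\ref{prop:reduction} hold for a pair $(\gamma,w)$ such that $\Omega\gamma_kw_k\leq Ke^{Kp^2/k}\,\mathfrak m$. Moreover,
\[
 \|\lambda N_T^{-1}N_T'-\lambda N^{-1}N'\|_1\leq K\frac pk,\qquad
 \|R_k-S_k\|_\infty\leq\frac Kk\gamma_kw_k .
\]
\end{lemma}

\begin{lemma}[Estimates for arbitrary data]\label{lem:crude}
For all data, take $\rho_\ty=\varepsilon_1n_\ty/\chi$, where $\varepsilon_1>0$ is small and depends only on $r$. The hypotheses of Proposition~\ref{prop:reduction} hold with $w_j=1$ and a sequence $\gamma$ such that $\Omega\gamma_k\leq K^n\mathfrak m$.
\end{lemma}

\begin{proof}[Proof of Lemmas~\ref{lem:sharp} and \ref{lem:crude}]
See Appendices~\ref{app:sharp} and \ref{app:crude}.
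\end{proof}

\begin{lemma}[The principal coefficient]\label{lem:principal}
In the main range,
\[
 \Gamma(k)\,[x_{[n]}][z^0]\bigl(u(\omega z)-u(z)\bigr)^{-k}
 =(-1)^{g-1+|d|}\,\mathfrak m\Bigl(e^{-Q(\mm)}+O\Bigl(\frac{1+p}ke^{Kp^2/k}\Bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app:principal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

By \eqref{eq:C} and \eqref{eq:Taylor},
\begin{equation}\label{eq:CF}
 C(\mm)=(-1)^{g-1+|d|}\,\frac{\alpha_1}{\mathfrak m}\,[x_{[n]}]\cF_k .
\end{equation}

\paragraph{The main range.}
Proposition~\ref{prop:reduction} and Lemma~\ref{lem:sharp} give
\[
 [x_{[n]}]\cF_k=-[x_{[n]}]\Res\tr\bigl(N^{-1}N'S_k\bigr)+O\Bigl(\frac{1+p}ke^{Kp^2/k}\,\mathfrak m\Bigr).
\]
The components of $N^{-1}\mathbf n(y)$ are the Lagrange polynomials $\frac{y^r-\lambda}{rz_l^{r-1}(y-z_l)}$. Differentiating them at $y=z_{l\pm1}$, we find
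\[
 (N^{-1}N')_{l,l\pm1}=\frac1{r\lambda(\omega^{\pm1}-1)},\qquad
 \frac{\kappa_\pm}{\omega^{\pm1}-1}=-\frac1{2\pi\alpha_1}.
\]
Since $k$ is even, the $2r$ series $(u_l-u_{l\pm1})^{-k}$ have the same constant term in $z$. Therefore
\[
 -\Res\tr\bigl(N^{-1}N'S_k\bigr)=\frac{\Gamma(k)}{\pi\alpha_1}\,[z^0]\bigl(u(\omega z)-u(z)\bigr)^{-k}.
\]
Lemma~\ref{lem:principal} and \eqref{eq:CF} now give \eqref{eq:main}, because $g\leq k\leq2g$.

\paragraph{The remaining data.}
Proposition~\ref{prop:reduction}, Lemma~\ref{lem:crude} and \eqref{eq:CF} give $|C(\mm)|\leq K^n$. If $p>\varepsilon_0k$, then \eqref{eq:nbound} implies $n\leq Kp\leq Kp^2/g$, while $(1+p)/g\geq\varepsilon_0$. If $p\leq\varepsilon_0k$ and $k<k_0$, then $g$ and $n$ are bounded. Since $0<e^{-Q}\leq1$, inequality \eqref{eq:main} holds in both cases after increasing $K$. This ends the proof of Theorem~\ref{thm:main}. \qed

\section{Conclusion and Outlook}

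We have obtained the large genus asymptotics of the $r$-spin intersection numbers with arbitrarily many descendants and $O(\sqrt g)$ primary insertions (Theorem~\ref{thm:main}). The decisive point is the regularity of the wave matrix in action coordinates (Lemma~\ref{lem:separation} and Proposition~\ref{prop:late}), which takes the place of the positivity available for $r=2$. Two questions are left open.
\begin{itemize}
\item When $p$ is proportional to $g$, we prove only an upper bound. An asymptotic equivalent would require keeping the signs of the whole genus zero series $u_-$.
\item The same strategy may apply to the simple singularities of types $D$ and $E$. It would need analogues of Lemma~\ref{lem:separation} and Proposition~\ref{prop:late} for the corresponding root systems.
\end{itemize}

\appendix

\section{Proof of Proposition~\ref{prop:late}}\label{app:late}

Choose $1<\mathsf L<\mathsf L'<2$, with $\mathsf L'<\alpha_2/\alpha_1$ if $r\geq4$. Fix $l$.

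\paragraph{Step 1. The inverse of the phase.}
Let $y(\sigma)$ be a holomorphic solution near $\sigma=0$ of $\Phi_{b(\delta)}(y)=u_l-\sigma^2$ with $y(0)=y_l$. Its derivative $\dot y$ satisfies $\dot y(0)^2=2/f_l$. Gaussian integration gives
\begin{equation}\label{eq:Laplace}
 (D\hat R_j)_{e,l}=\varrho_l\,\frac{\Gamma(j+\frac12)}{\sqrt\pi\,\dot y(0)}\,[\sigma^{2j}]\bigl(y^e\dot y\bigr).
\end{equation}
The algebraic function $y(\sigma)$ is locally bounded, and it can be singular only where $u_l-\sigma^2$ is another critical value $u_{l'}$.

Call $l'\neq l$ \emph{near} if $|u_l-u_{l'}|<\mathsf L'\mathsf d(\delta)$. By Lemma~\ref{lem:separation}, a near index equals $l\pm1$, and all critical values are at mutual distance at least $\mathsf d(\delta)$. Since $\mathsf L'<2$, no critical value lies inside the segment $[u_l,u_{l'}]$ when $l'$ is near. This segment has two lifts issuing from $y_l$, corresponding to the two roots of $\sigma^2=\Delta$, where $\Delta=u_l-u_{l'}$. Radial continuation of $y(\sigma)$ is singular at such a root $\sigma_*$ exactly when the lift ends at $y_{l'}$. In that case $y$ has a convergent Puiseux expansion
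\begin{equation}\label{eq:Puiseux}
 y=y_{l'}+b_*(1-\sigma/\sigma_*)^{1/2}+\cdots,\qquad b_*^2=-4\Delta/f_{l'} .
\end{equation}
At most one of the lifts ends at $y_{l'}$. Otherwise they would bound a domain on whose boundary the nonconstant harmonic function $\operatorname{Im}((\Phi_b-u_l)/\Delta)$ vanishes. When such a lift exists, put
\[
 \kappa=-\frac{\varrho_l\,b_*}{2\sqrt2\,\pi\,\varrho_{l'}\,\dot y(0)\,\sigma_*}.
\]
From $\varrho_l^2=r\omega^{-l}/f_l$ and \eqref{eq:Puiseux}, we obtain $\kappa^2=-\omega^{l'-l}/4\pi^2$.

\paragraph{Step 2. The base point.}
Let $\delta=0$, $l=0$ and $l'=1$, so that $\Phi(y)=y-\frac{y^{r+1}}{r+1}$. We have $|\Phi|\geq c$ on the unit circle. By Rouch\'e's theorem, for $|u|<c$ the equation $\Phi(y)=u$ has a unique root $\Upsilon(u)$ in the unit disc. It satisfies $\Upsilon(\omega u)=\omega\Upsilon(u)$. As $u\to c$ nontangentially, $\Upsilon(u)=1-\sqrt{2(c-u)/r}+O(c-u)$, with the principal root. The chord $[c,c\omega]$ therefore lifts to an arc from $1$ to $\omega$.

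Take $\dot y(0)=\sqrt{2/r}$, so that $\sigma_*=-\sqrt\Delta$ with $\Delta=c(1-\omega)$. For $u=c-\sigma^2$ we have $c-u/\omega=\bar\Delta(1-\sigma^2/\Delta)$, whence $b_*=-2\omega\sqrt{\bar\Delta/r}$. Since $\arg\Delta=\frac\pi r-\frac\pi2$,
\[
 \kappa=-\frac\omega{2\pi}\,e^{-\ii\arg\Delta}=\kappa_+ .
\]
Complex conjugation gives $\kappa=\kappa_-$ for $l'=-1$. The symmetry $y\mapsto\omega y$ gives the same values for every $l$.

\paragraph{Step 3. Continuation in $\delta$.}
Suppose that $l'=l\pm1$ is near for $\delta$. It is then near for $s\delta$ for all $s\in[0,1]$. Indeed, $\mathsf d(s\delta)=(1-s)A+s\,\mathsf d(\delta)$, while $|u_l-u_{l'}|$ is convex in $s$ and equals $A$ at $s=0$. The lifts thus vary continuously with $s$, and exactly one of them ends at $y_{l'}$ throughout. As $\kappa$ is continuous and $\kappa^2$ is constant, we have $\kappa=\kappa_\pm$ at $\delta$.

\paragraph{Step 4. Extraction of the coefficients.}
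By compactness, it suffices to prove \eqref{eq:late} in a neighbourhood of each point $\delta^0$. Choose $\sigma_0>0$ with $\mathsf L\,\mathsf d(\delta^0)<\sigma_0^2<\mathsf L'\mathsf d(\delta^0)$ and with $\sigma_0^2$ different from every $|u_l-u_{l'}|$. These conditions persist near $\delta^0$. The function $y^{e+1}$ is holomorphic and bounded in the disc $|\sigma|<\sigma_0$, slit radially outwards from at most two points $\sigma_*$. Apply Cauchy's formula on the boundary of this slit disc, as in \cite[Chapter~VI]{FS}. Uniformly near $\delta^0$, we get
\[
 [\sigma^{2j}]\bigl(y^e\dot y\bigr)
 =\sum_{\sigma_*}\frac{\sigma_*^{-2j-1}}{\sqrt{2j}}\Bigl(-\frac{y_{l'}^e\,b_*}{2\sqrt\pi}+O(j^{-1})\Bigr)+O\bigl(j\sigma_0^{-2j}\bigr).
\]
Substitution in \eqref{eq:Laplace} gives
\[
 (D\hat R_j)_{e,l}=\Gamma(j)\sum_{\sigma_*}\bigl(D_{e,l'}\,\kappa_\pm+O(j^{-1})\bigr)(u_l-u_{l'})^{-j}+O\bigl(\Gamma(j)\,j^{3/2}\sigma_0^{-2j}\bigr).
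\]
The last error is $O(\Gamma(j)(\mathsf L\,\mathsf d(\delta))^{-j})$. So are the terms of $\hat S_j$ with $|u_l-u_{l\pm1}|>\sigma_0^2$. Multiplying by the bounded matrix $D^{-1}$ proves \eqref{eq:late}. \qed

\section{Proofs of the Norm Estimates}\label{app:norms}

\subsection{Proof of Lemma~\ref{lem:convolution}}\label{app:convolution}

For $1\leq i\leq j/2$, we have $\Gamma(i)\Gamma(j-i)/\Gamma(j-1)=\binom{j-2}{i-1}^{-1}\leq2^{1-i}$. Hence
\begin{equation}\label{eq:Bender}
 \sum_{1\leq i\leq j/2}i^{2r+1}\gamma_i\gamma_{j-i}\leq\frac Kj\gamma_j .
\end{equation}
In each product $\phi_i\psi_{j-i}$, bound the factor of lower order in $1$-norm and the other in $\infty$-norm. This proves \eqref{eq:convolution}. Using the $1$-norm for both factors bounds $\sum_{0<i<j}\|\phi_i\psi_{j-i}\|_1$ by $Kj^{2r-1}\gamma_j$. Thus $\phi\psi$ is tame.

For the recursively defined series, let $M_j=\max_{1\leq i\leq j}\|\phi_i\|_1/(i^{2r}\gamma_i)$. The recursion and \eqref{eq:Bender} give $M_j\leq\max(M_{j-1},\,K+KM_{j-1}/j)$. Hence $M_j$ is bounded by a constant depending only on $r$. The numbers $\max_{1\leq i\leq j}\|\phi_i\|_\infty/(\gamma_iw_i)$ then satisfy an inequality of the same form, and are also bounded. The inverse $\psi^{-1}$ obeys the same recursion without the projection. \qed

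\subsection{Proof of Lemma~\ref{lem:sharp}}\label{app:sharp}

\paragraph{Step 1. The series $u_-$ and $Y_0$.}
The radii of the primary types have sum at most $p/\chi$, and all the radii have sum at most $1$. Let $f$ be $u_-$ or $Y_0-I$. By Lemma~\ref{lem:family} and the multinomial formula, the terms of $f$ with $q$ primary positions contribute at most
\[
 \sum_{s=q}^{(r+1)q}K^s\binom sq\Bigl(\frac p\chi\Bigr)^q\leq\Bigl(\frac{Kp}\chi\Bigr)^q
\]
to $\|f\|_1$. Applying $\lambda\partial_\lambda$ costs a factor $q+1$. For small $\varepsilon_0$, we obtain
\[
 \|u_-\|_1+\|\lambda u_-'\|_1\leq K_1\frac{p^2}{k^2},\qquad
 \|Y_0-I\|_1+\|\lambda Y_0'\|_1\leq K\frac pk\leq\frac12 .
\]
All the assertions about $u_-$ and $N_T=Y_0N$ follow.

\paragraph{Step 2. Composition.}
In \eqref{eq:pullback}, write $\delta=\delta^++\delta^-$, where $\delta^+$ comes from $\xi$ and $\delta^-$ from $u_-$. Put $\eta=\frac1k+2K_1\frac{p^2}{k^2}$, so that $\|\delta_a^-\|_1\leq\eta/2$. For complex variables $X=(X_\ty)$, let $\delta_a(X)$ be the sum of the two $X_\ty$ with label $a$. If $\phi$ is holomorphic in $\delta$, then $\phi(\delta^+)_\nu$ is at most the norm of the coefficient of $X^\nu$ in $\phi(\delta(X))$.

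Let $\phi^*(X)$ be the supremum of $|\phi|$ on the polydisc of radius $\eta$ centred at $\delta(X)$. Expand $\phi(\delta^++\delta^-)$ in powers of $\delta^-$, and apply Cauchy's estimates first on this polydisc and then in $X$. For $\eta'>0$, this gives
\begin{equation}\label{eq:composition}
 \|\phi(\delta)\|_\infty\leq K\operatorname*{mean}_{|X_\ty|=\rho_\ty}\phi^*(X),\qquad
 \|\phi(\delta)\|_1\leq K\prod_\ty\Bigl(1+\frac{\rho_\ty}{\eta'}\Bigr)\sup_{|X_\ty|\leq\rho_\ty+\eta'}\phi^*(X),
\end{equation}
provided that $\phi$ is holomorphic on the polydiscs involved.

\paragraph{Step 3. Tameness of $R$.}
Set $B=A-\sum_\ty\alpha_\ty\rho_\ty=Ak/\chi$, so that $B\geq2\mathsf d_0$. On the torus $|X_\ty|=\rho_\ty$ we have $\mathsf d(\delta(X))\geq B$. For each $l$, write $X_\ty=\rho_\ty e^{\ii(\vartheta_\ty+\vartheta^0_\ty)}$ with suitable constant phases $\vartheta^0_\ty$. Then
\[
 |u_l-u_{l+1}|=\Bigl|A-\sum_\ty\alpha_\ty\rho_\ty e^{\ii\vartheta_\ty}\Bigr|
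 \geq B+\sum_\ty\alpha_\ty\rho_\ty(1-\cos\vartheta_\ty)
 \geq B\exp\Bigl(\frac1K\sum_\ty\rho_\ty(1-\cos\vartheta_\ty)\Bigr).
\]
The mean of $|u_l-u_{l+1}|^{-j}$ over the torus is therefore at most $KB^{-j}w_j$, where
\[
 w_j=\prod_\ty(1+j\rho_\ty)^{-1/2}.
\]
Since $w_j\geq(1+j)^{1-r}$, we also have $\mathsf L^{-j}\leq Kw_j/j$.

For small $\varepsilon_0$ and large $k_0$, moving each $\delta_a$ by at most $\eta$ keeps $\mathsf d\geq\mathsf d_0$. It decreases $\mathsf d$ and $|u_l-u_{l+1}|$ by a factor at most $e^{K_2\eta}$. Define $\gamma_j=\Gamma(j)B^{-j}e^{K_2j\eta}$. Proposition~\ref{prop:late} and the first estimate in \eqref{eq:composition} give
\[
 \|S_j\|_\infty\leq K\gamma_jw_j,\qquad\|R_j-S_j\|_\infty\leq\frac Kj\gamma_jw_j .
\]
The second estimate, with $\eta'$ a small constant divided by $j$, gives $\|R_j\|_1\leq Kj^{2r-2}\gamma_j$. Thus $R$ is tame.

\paragraph{Step 4. The normalisation.}
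We have $k\rho_\ty\geq n_\ty/K$ and $n_\ty!\leq K(1+n_\ty)^{1/2}(n_\ty/e)^{n_\ty}$. Hence
\[
 \Omega w_k\leq K\Bigl(\frac\chi{eA}\Bigr)^n\prod_i\alpha_{a_i},\qquad
 \Gamma(k)B^{-k}\leq\frac K{\sqrt k}\Bigl(\frac\chi{eA}\Bigr)^k .
\]
By Stirling's formula and $\chi\leq Kk$, the product of these two bounds is at most $K\mathfrak m$. Finally, $e^{K_2k\eta}\leq Ke^{Kp^2/k}$. \qed

\subsection{Proof of Lemma~\ref{lem:crude}}\label{app:crude}

The radii now have sum $\varepsilon_1n/\chi\leq\varepsilon_1$. For small $\varepsilon_1$, Lemma~\ref{lem:family} shows that $\xi$, $u_-$, $\lambda u_-'$, $Y_0-I$ and $\lambda Y_0'$ all have $1$-norm at most $K_3\varepsilon_1n/\chi$. Expand $\hat R_j$ at $\delta=0$ and apply Cauchy's estimates on the polydisc of radius $4K_3\varepsilon_1n/\chi$. Proposition~\ref{prop:late} and Lemma~\ref{lem:separation} give
\[
 \|R_j\|_\infty\leq\|R_j\|_1\leq K\gamma_j,\qquad\gamma_j=\Gamma(j)A^{-j}e^{Kjn/\chi}.
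\]
Thus $R$ is tame with $w_j=1$. Moreover, $\Omega\leq(\chi/\varepsilon_1)^n$. Since $\frac{k+i}{i+1}\geq\frac{\chi-1}n$ for $0\leq i<n$, we have $\Gamma(\chi)/\Gamma(k)\geq(\chi/2e)^n$. It follows that $\Omega\gamma_k\leq K^n\mathfrak m$. \qed

\section{Proof of Lemma~\ref{lem:principal}}\label{app:principal}

\paragraph{Step 1. An exact expansion.}
Put $z=\zeta e^{-\pi\ii/r}$ and $\tilde x_i=(-1)^{d_i}x_i$. A term $z^m$ of $u$ contributes $2\ii\sin(\pi m/r)\zeta^m$ to $u(\omega z)-u(z)$. Therefore
\[
 u(\omega z)-u(z)=-\ii\Bigl(A\zeta^{r+1}-\sum_i\alpha_{a_i}\tilde x_i\zeta^{m_i}+\sum_I\beta_I\,\tilde x_I\,\zeta^{-\mu(I)}\Bigr),
\]
where the last sum comes from $u_-$ and $\mu(I)=\sum_{i\in I}(r+1-m_i)-r-1$. Call $I$ a \emph{cluster} if it occurs in this sum, and let $q(I)$ be its number of primary positions. By Lemma~\ref{lem:family},
\[
 q(I)\geq2,\qquad |I|\leq(r+1)q(I),\qquad|\beta_I|\leq K^{|I|}|I|! .
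\]
Raise the expression to the power $-k$. By \eqref{eq:selection}, the coefficient of $x_{[n]}$ is independent of $\zeta$. It is a sum over the partitions of $[n]$ into clusters and singletons. The left-hand side of Lemma~\ref{lem:principal} thus equals $(-1)^{g-1+|d|}\mathfrak m\,\Xi$, where
\begin{equation}\label{eq:Xi}
 \Xi=\sum_{\mathcal P}\frac{\chi^{s}\,\Gamma(\chi-s)}{\Gamma(\chi)}\prod_{I\in\mathcal P}(-v_I),\qquad
 v_I=\frac{\beta_I\,(A/\chi)^{|I|-1}}{\prod_{i\in I}\alpha_{a_i}},\qquad s=\sum_{I\in\mathcal P}(|I|-1).
\end{equation}
Here $\mathcal P$ runs over the families of pairwise disjoint clusters.

\paragraph{Step 2. Clusters with two primary positions.}
Let $I=\{i_1,i_2\}\cup L$, where $i_1,i_2$ are primary and $L$ consists of descendants. The condition $\mu(I)\geq1$ forces $d_j=1$ for $j\in L$, and $\mu(I)$ is then the integer $\mu\leq r-1$ of \eqref{eq:Q}. In the genus zero number $\langle\tau_\mu\prod_{i\in I}\tau_{m_i}\rangle_0$, Witten's class has degree zero and equals $1$. This number is therefore $\int_{\overline{\mathcal M}_{0,|L|+3}}\prod_{j\in L}\psi_j=|L|!$. Equations \eqref{eq:genus0} and \eqref{eq:Taylor} give
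\[
 \beta_I=\alpha_\mu\,r^{-1-|L|}\,|L|!\;a_{i_1}a_{i_2}\prod_{j\in L}a_j(r+a_j).
\]
Consequently, $\sum_{q(I)=2}v_I=Q(\mm)$.

\paragraph{Step 3. Exponentiation.}
Put $M=4(2r+3)$ and $\bar v_I=|v_I|M^{|I|}$. There are at most $p^qn^j/(q!\,j!)$ subsets with $q$ primary positions and $j$ descendants. Hence the clusters with $q(I)=q$ contribute at most $\chi(Kp/\chi)^q$ to $\sum\bar v_I$. Those containing a given position contribute at most $K(Kp/\chi)^{q-1}$. For small $\varepsilon_0$, it follows that
\[
 \Sigma:=\sum_I\bar v_I\leq K\frac{p^2}k,\qquad
 \sum_{q(I)\geq3}\bar v_I\leq K\frac{p^3}{k^2},\qquad
 \max_i\sum_{I\ni i}\bar v_I\leq K\frac pk .
\]
We now make three replacements in \eqref{eq:Xi}.

First, the ratio of Gamma functions is $\prod_{i=1}^s\frac\chi{\chi-i}$, with $\chi-i\geq k$. It differs from $1$ by at most $s^2(2r+3)^s/k\leq M^s/k$. Replacing it by $1$ costs at most $e^\Sigma/k$.

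Second, dropping the disjointness condition turns the sum into $\exp(-\sum_Iv_I)$. The cost is at most
\[
 e^\Sigma\sum_{I\cap I'\neq\emptyset}|v_I||v_{I'}|\leq e^\Sigma\,\Sigma\,\frac{Kp}k .
\]

Third, removing the clusters with $q(I)\geq3$ from the exponent costs at most $Ke^\Sigma p^3/k^2$.

Since $p^3/k^2\leq\frac pke^{p^2/k}$, we conclude that $\Xi=e^{-Q(\mm)}+O\bigl(\frac{1+p}ke^{Kp^2/k}\bigr)$. \qed

\end{document}
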